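\documentclass[11pt,a4paper]{article}
\usepackage[margin=26mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Hy}{\mathbb H}
\newcommand{\II}{\mathrm{II}}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\Li}{\mathcal L}
\newcommand{\V}{\mathcal V}
\newcommand{\Co}{\mathcal C}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\arcosh}{arcosh}
\DeclareMathOperator*{\osc}{osc}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
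\setlist{itemsep=3pt,topsep=4pt}
\title{Renormalised area in pseudo-hyperbolic space:\\ Weil--Petersson boundaries in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The renormalised area of a complete maximal surface $M$ in the pseudo-hyperbolic space $\Hy^{2,q}$ is $\int_M|\II|^2$. Seppi, Smith and Toulisse asked for a description of its finiteness in terms of the curve at infinity. The answer was known only for $q=1$.

We solve the problem for every $q$. Send a point of the curve to infinity, so that the curve becomes the graph of a $1$-Lipschitz map $F:\R\to\R^q$. The renormalised area is finite exactly when $|F'|<1$ almost everywhere and
\[
 \iint_{\R^2}\frac{d_{\mathbb B}(F'(t),F'(t'))^2}{(t-t')^2}\,dt\,dt'<\infty,
\]
where $d_{\mathbb B}$ is the hyperbolic distance of the Klein ball.

More generally, for a complete maximal $p$-submanifold of $\Hy^{p,q}$ and any $s>p-1$, we prove that $\II\in L^s$ if and only if a conformally invariant energy of the boundary sphere is finite. The energy is an indefinite analogue of the M\"obius energy of a knot. No smoothness, acausality or quasisymmetry of the boundary is assumed. For uniformly spacelike boundaries the condition is membership of the critical Sobolev class $W^{1+(p-1)/s,s}$.
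\end{abstract}

\tableofcontents

\section{Introduction}
A complete maximal submanifold of pseudo-hyperbolic space is determined by its sphere at infinity, so integrability of its curvature must be a regularity property of that sphere. Let $E=\R^{p,q+1}$ carry a bilinear form with $p\ge2$ positive and $q+1\ge2$ negative directions, and put
\[
 \Hy^{p,q}=\{x\in E:\ip xx=-1\},\qquad k=p-1 .
\]
A \emph{maximal submanifold} is a connected spacelike $p$-dimensional submanifold $M\subset\Hy^{p,q}$ with zero mean curvature. When $M$ is complete its limit rays form a Lipschitz $k$-sphere $\Lambda$ of null rays, which may have lightlike tangents and may contain lightlike segments. The quantities studied here are
\begin{equation}\label{area}
 \A_s(M)=\int_M|\II|^s,\qquad k<s<\infty .
\end{equation}
For $p=s=2$ this is the \emph{renormalised area}.

We compare \eqref{area} with an integral over $\Lambda\times\Lambda$. Let $\xi(u)$ and $\eta(v)$ be local bi-Lipschitz parametrisations of $\Lambda$ by null vectors. On the set where $\ip\xi\eta\ne0$ define two measures,
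\begin{equation}\label{measures}
 d\Li=\Bigl|\det\frac{\partial^2\log|\ip\xi\eta|}{\partial u_i\,\partial v_j}\Bigr|\,du\,dv,\qquad
 d\V=\frac{\bigl(\det\ip{\partial_i\xi}{\partial_j\xi}\,\det\ip{\partial_i\eta}{\partial_j\eta}\bigr)^{1/2}}{|\ip\xi\eta|^k}\,du\,dv,
\end{equation}
and extend them by zero. Neither depends on the coordinates or on the scaling of $\xi$ and $\eta$, so both are invariant under $\mathrm O(p,q+1)$. We shall see that $\V\le\Li$. The \emph{conformal angle} $\theta\in[0,\infty]$ and the \emph{energy} are defined by
\begin{equation}\label{energy}
 d\V=\sech\theta\,d\Li,\qquad \E_s(\Lambda)=\iint_{\Lambda\times\Lambda}\tanh^s\theta\,d\Li .
\end{equation}
We write $\E_s(\Lambda;G)$ for the integral over $G\subset\Lambda\times\Lambda$.

\subsection{Main results}
Send any point $\zeta\in\Lambda$ to infinity by a Minkowski chart. The part of $\Lambda$ in the chart is then the graph of a $1$-Lipschitz map $F:\R^k\to\R^q$ (Lemma~\ref{graphs}), which we call a \emph{graph function} of $\Lambda$. Put
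\[
 d\nu=|t-t'|^{-2k}\,dt\,dt',\qquad \bar t=\tfrac12(t+t') .
\]
When $k=1$ let $\mu(t,t')=(F(t')-F(t))/(t'-t)$ be the slope of a chord. The spacelike slopes fill the open unit ball of $\R^q$. We give this ball the Klein metric $d_{\mathbb B}$ of curvature $-1$, which is invariant under Lorentz transformations.

\begin{mainthm}[Surfaces of finite renormalised area]\label{thmA}
Let $M\subset\Hy^{2,q}$ be a complete maximal surface, let $F:\R\to\R^q$ be any graph function of its boundary, and let $1<s<\infty$. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\A_s(M)<\infty$.
\item $|F'|<1$ almost everywhere and $\displaystyle\iint d_{\mathbb B}\bigl(F'(t),F'(t')\bigr)^s\,d\nu<\infty$.
\item Every chord is spacelike and $\displaystyle\iint d_{\mathbb B}\bigl(\mu(t,t'),\mu(t,\bar t\,)\bigr)^s\,d\nu<\infty$.
\end{enumerate}
Every $1$-Lipschitz map satisfying \textup{(ii)} is a graph function of the boundary of such a surface.
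\end{mainthm}

At $s=2$ this solves the problem posed by Seppi--Smith--Toulisse \cite[Section~1.5]{SST}, who proved that a $C^{3,\alpha}$ spacelike boundary is sufficient. Their model was Bishop's theorem \cite{BishopAnn} that the Weil--Petersson curves are the boundaries of the minimal surfaces of finite renormalised area in $\Hy^3$. The closest earlier result is due to Diaf--Moriani--Sma\"i--Smith--Trebeschi \cite{DMSST}. They treat $q=1$, $s=2$, with $\Lambda$ the graph of a circle homeomorphism $\varphi$, and show that the area is finite exactly when $\varphi$ is Weil--Petersson. In that case $\operatorname{artanh}F'=\frac12\log\varphi'$, and (ii) is Shen's condition $\log\varphi'\in H^{1/2}$ \cite{Shen} written in the parameter $t=\frac12(x+\varphi(x))$. For $q\ge2$ the curve is no longer the graph of a circle map, and the role of $\log\varphi'$ passes to a map into hyperbolic $q$-space. Condition (iii) is a vector-valued relative of the midpoint conditions of Bishop \cite{BishopRMI} and Martin--Yao \cite[Section~6]{MY}.

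\begin{mainthm}[Curvature and boundary energy]\label{thmB}
Let $M\subset\Hy^{p,q}$ be a complete maximal submanifold with boundary $\Lambda$, and let $p-1<s<\infty$. Then
\[
 \A_s(M)<\infty\quad\Longleftrightarrow\quad\E_s(\Lambda)<\infty .
\]
There are constants $c,C>0$, depending only on $p,q,s$, such that $\E_s(\Lambda)\le C\A_s(M)$ always, and $\A_s(M)\le C\E_s(\Lambda)$ whenever $\E_s(\Lambda)\le c$.
\end{mainthm}

The range of exponents is that of \cite[Theorem~B]{SST}, where finiteness of $\A_s$ is proved for $C^{3,\alpha}$ spacelike boundaries. We know of no earlier necessary and sufficient condition when $(p,q)\ne(2,1)$. The energy has Riemannian predecessors. Up to a factor between $1$ and $2$, $\E_2$ is the mass of $\Li-\V$. For spacelike $\Lambda$ this is $\iint(\cosh\theta-1)\,d\V$, the indefinite form of the Doyle--Schramm cosine formula for the M\"obius energy \cite{OHara,FHW}. Kusner--Sullivan \cite{KS} extended that formula to submanifolds. For knots, the form underlying $\Li$ is studied by Langevin--O'Hara \cite{LO}.

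\begin{mainthm}[Uniformly spacelike boundaries]\label{thmC}
In the setting of Theorem~\ref{thmB}, suppose that $\Lambda$ has a graph function with $\Lip F<1$. Then
\[
 \A_s(M)<\infty\quad\Longleftrightarrow\quad\iint\|DF(t)-DF(t')\|^s\,d\nu<\infty .
\]
Also, $\A_s(M)<\infty$ for every spacelike boundary of class $C^{1,\gamma}$ with $(p-1)/s<\gamma\le1$.
\end{mainthm}

The integral is the $s$th power of the homogeneous $W^{k/s,s}$ seminorm of $DF$. The corresponding description of knots of finite M\"obius energy is Blatt's \cite{Blatt}. The hypothesis $\Lip F<1$ is a real restriction, since an $H^{1/2}$ map into hyperbolic space can be unbounded.

\subsection{Organisation and method}
Section~\ref{charts} computes the energy in a chart and shows, by means of monotone maps, that finite energy excludes lightlike tangents almost everywhere. Section~\ref{interior} controls the shape of $\Lambda$ seen from a point of $M$ by an envelope $\sigma$ of $|\II|$, and assigns centres in $M$ to triples of points. Section~\ref{upper} proves $\E_s\le C\A_s$ by integrating a local estimate over the centres. Section~\ref{lower} proves the converse, first by rescaling and then by linearising at the points where $\sigma=|\II|$. Section~\ref{sobolev} deduces Theorems~\ref{thmA} and \ref{thmC}.

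The comparison of curvature with the thickness of the convex hull follows Seppi \cite{Seppi} and Bishop \cite{BishopAnn}. Gradients of horofunctions and rescaling by cocompactness are used for surfaces by Labourie--Toulisse \cite{LT}.

\subsection{Conventions and quoted results}
Dot products and lengths $|\cdot|$ are positive definite, also on negative definite subspaces of $E$. The symbol $\|\cdot\|$ without a subscript is the operator norm. Constants $c,C$ depend only on $p,q,s$ unless we say otherwise. A null ray and a vector spanning it are denoted by the same letter.

A \emph{splitting} is an orthogonal decomposition $E=\R^p\oplus\R^{q+1}$ into a positive and a negative subspace. An \emph{admissible sphere} is the set $\Lambda$ of rays
\[
 \xi(u)=(u,f(u)),\qquad f:\Sp^k\to\Sp^q\ \text{$1$-Lipschitz},
\]
provided it contains no pair of opposite rays. The Lipschitz condition says that $\ip\xi\eta\le0$ on $\Lambda\times\Lambda$. The definition does not depend on the splitting. Neither do the null sets of $\Lambda$ or its points of differentiability. We shall use the maximality property
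\begin{equation}\label{maximality}
 z\ne0,\quad\ip zz\ge0,\quad\ip z\eta\le0\ \text{ for all }\eta\in\Lambda\quad\Longrightarrow\quad z\in\Lambda .
\end{equation}
To see it, write $z=(v,w)$ with $|w|\le|v|$ and test against $\xi(v/|v|)$; this forces $w=|v|f(v/|v|)$. A sphere is \emph{round} if it lies in a subspace of signature $(p,1)$. The convex cone generated by $\Lambda$, without the origin, is denoted by $\Co$.

The following facts are taken from \cite{SST}; for $p=2$ see also \cite{LTW}.
\begin{enumerate}[label=\textup{(M\arabic*)}]
\item A complete maximal submanifold $M$ is properly embedded, its limit rays form an admissible sphere $\Lambda$, and $M\subset\Co$. Distinct points of $M$ satisfy $\ip xy<-1$.
\item The map $M\mapsto\Lambda$ is a homeomorphism onto the space of admissible spheres, for smooth convergence on compact sets and uniform convergence of the maps $f$ \cite[Theorem~A]{SST}.
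\item The group $\mathrm O(p,q+1)$ acts cocompactly on the space of pointed complete maximal submanifolds \cite[Theorem~5.1]{SST}.
\end{enumerate}
By (M1), a round sphere bounds a totally geodesic $\Hy^p$. By (M3), $|\II|\le C$, and local elliptic estimates and lower bounds for the volume of unit balls are uniform. The Gauss equation gives $\mathrm{Ric}\ge-k$. Writing $d$ and $dy$ for distance and volume in $M$, volume comparison therefore gives
\begin{equation}\label{growth}
 \int_Me^{-\lambda d(x,y)}\,dy\le C_\lambda\qquad(\lambda>k).
\end{equation}
The position vector $y$ satisfies $\nabla^2y=\II+y\,g_M$, and hence $\Delta y=py$.

\section{The energy in a Minkowski chart}\label{charts}
This section concerns an admissible sphere alone. If one of the two points in \eqref{measures} is placed at infinity, the density of $\Li$ becomes the Jacobian of a monotone map. Both the compactness lemma and the exclusion of lightlike tangents rest on this fact.

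\subsection{Charts and monotone maps}
Let $\xi\in\Lambda$, choose a null vector $\xi^*$ with $\ip\xi{\xi^*}=-1$, and identify $\{\xi,\xi^*\}^\perp$ isometrically with $\R^{k,q}$. The \emph{Minkowski chart at $\xi$} is
\begin{equation}\label{chart}
 \iota(m)=\xi^*+m+\tfrac12\ip mm\,\xi,\qquad\ip{\iota(m)}{\iota(m')}=-\tfrac12\ip{m-m'}{m-m'} .
\end{equation}
Its image consists of the null vectors $\eta$ with $\ip\xi\eta=-1$. Two charts at the same ray differ by an affine similarity of $\R^{k,q}$.

Given a splitting and $\xi=\xi(u)$, the \emph{adapted chart} has $\xi^*=\frac12(-u,f(u))$ and $\R^{k,q}=T_u\Sp^k\oplus T_{f(u)}\Sp^q$. Put $\kappa=-\ip{\xi(u)}{\xi(v)}$. If $\kappa>0$, the coordinates of $\xi(v)$ are
\begin{equation}\label{adapted}
 m=\frac1\kappa\Bigl(v-(u\cdot v)u,\ f(v)-\bigl(f(u)\cdot f(v)\bigr)f(u)\Bigr),\qquad\text{and}\qquad\frac1\kappa\le C(1+|m|^2),
\end{equation}
where $|m|$ is Euclidean length. The inequality holds because $\iota(m)=\xi(v)/\kappa$.

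\begin{lemma}[Entire graphs]\label{graphs}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item In a chart at $\xi$, the set $\Lambda\setminus\xi^\perp$ is the graph of a $1$-Lipschitz map $F:\R^k\to\R^q$.
\item Let $a:\R^k\to\R^q$ be linear with $\|a\|\le1$, and let $H(t)=t-a^{\mathsf T}F(t)$. The convex hull of $H(\R^k)$ has nonempty interior, and its volume is at most $\int_{\R^k}\det DH$.
\item If admissible spheres $\Lambda_j$ converge to $\Lambda$ and $u_j\to u$, then the graph functions in the adapted charts, written in convergent orthonormal frames, converge locally uniformly.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By \eqref{chart} the set is a $1$-Lipschitz graph over a subset of $\R^k$. That subset is closed because $\Lambda$ is closed, and open by invariance of domain. It is nonempty because admissibility gives $\kappa>0$ at $v=-u$.

(b) Suppose $e\cdot H$ is constant for a unit vector $e$. Then $ae\cdot(F(\lambda e)-F(0))=\lambda$ for all real $\lambda$. This forces $|ae|=1$ and $F(\lambda e)=F(0)+\lambda ae$, so the graph contains a whole null line. On that line $\iota$ is affine, and its two ends give opposite rays in $\Lambda$, which is impossible. Thus the hull has interior.

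Since $a^{\mathsf T}F$ is $1$-Lipschitz, $H$ is continuous and monotone, hence maximal monotone, and $\det DH\ge0$. By Minty's theorem \cite{Minty}, \cite[Theorem~12.41]{RW}, the range of a maximal monotone map of $\R^k$ contains the interior of its convex hull. The area formula gives the volume bound.

(c) Formula \eqref{adapted} at $v=-u_j$ shows that $F_j(0)\to F(0)$. Any subsequential limit of the $F_j$ has its graph in $\Lambda$, so it equals $F$.
\end{proof}

Let $f$ be differentiable at $u$, put $a=Df(u)$, and let $F$ be the graph function in the adapted chart at $\xi(u)$. For $\eta=\iota(t,F(t))$ the gradient at $u$ of $\log|\ip{\xi(\cdot)}\eta|$ is $-H(t)$. Using $t$ as the coordinate on the fibre over $u$, we obtain
\begin{equation}\label{densities}
 \begin{aligned}
 d\Li&=J\,dt\,du,& J&=\det(I-a^{\mathsf T}DF)\in[0,2^k],\\
 d\V&=W\,dt\,du,& W&=\bigl(\det(I-a^{\mathsf T}a)\det(I-DF^{\mathsf T}DF)\bigr)^{1/2}.
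 \end{aligned}
\end{equation}
We set $\theta=\infty$ wherever $W=0$, in particular if $\|a\|=1$. If $\|a\|\le\lambda<1$, then
\begin{equation}\label{angle}
 J\ge(1-\lambda)^k,\qquad W\le J,\qquad C_\lambda^{-1}\|DF-a\|\le\tanh\theta\le C_\lambda\|DF-a\| .
\end{equation}
The first bound is immediate. For $a=0$ the others follow from $\tanh^2\theta=1-\det(I-DF^{\mathsf T}DF)$. In general $W/J$ is an $\mathrm O(k,q)$-invariant of the two planes with slopes $a$ and $DF$. An element of a compact subset of $\mathrm O(k,q)$, depending on $\lambda$, takes $a$ to $0$, and it acts on the closed unit ball of slopes by a uniformly bi-Lipschitz map. This proves \eqref{angle}. It follows that in all cases
\begin{equation}\label{angle-upper}
 \tanh\theta\le C(\|a\|+\|DF\|).
\end{equation}

\begin{lemma}[Small energy on one fibre]\label{one-fibre}
Let $1$-Lipschitz maps $F_j$ converge locally uniformly to $F$, and let $a_j\to a$ with $\|a_j\|\le1$. Let $D$ be a ball with $\int_D\det(I-a^{\mathsf T}DF)>0$. Define $J_j,W_j,\theta_j$ from $a_j,F_j$ as above, and suppose that
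\[
 e_j=\Bigl(\int_D\tanh^s\theta_j\,J_j\,dt\Bigr)^{1/s}\longrightarrow0 .
\]
Then $\|a\|<1$ and $\osc_{t\in D}\,(F_j(t)-a_jt)=O(e_j)$.
\end{lemma}
\begin{proof}
Since $1-\sech\theta\le\tanh\theta$ and $J_j\le2^k$, H\"older's inequality gives $\int_D(J_j-W_j)\to0$. Jacobians of uniformly Lipschitz maps are weakly continuous, so $\int_DJ_j$ has a positive limit. As $W_j\le\det(I-a_j^{\mathsf T}a_j)^{1/2}$, we must have $\|a\|<1$. Now \eqref{angle} gives $\|DF_j-a_j\|_{L^s(D)}=O(e_j)$, and Morrey's inequality applies because $s>k$.
\end{proof}

\subsection{Finite energy excludes lightlike tangents}
\begin{proposition}[Spacelike tangents]\label{spacelike}
If $\E_s(\Lambda)<\infty$, then $\|Df\|<1$ almost everywhere, and $\Lambda\cap\zeta^\perp$ has measure zero for every $\zeta\in\Lambda$. If moreover $k=1$, no two distinct points of $\Lambda$ are orthogonal.
\end{proposition}
\begin{proof}
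Suppose $\|Df\|=1$ on a set of positive measure. On the fibres over that set $\tanh\theta=1$, so $\int J\,dt<\infty$ on one of them, say over $\xi=\xi(u)$. A convex set with interior and finite volume is bounded. Lemma~\ref{graphs}(b) therefore gives $|H|\le R$ for some $R$. Thus, for $Z=D\xi(u)e$,
\[
 |\ip Z\eta|\le R\,|e|\,|\ip\xi\eta|\qquad(\eta\in\Lambda).
\]
The case $\ip\xi\eta=0$ is included, since then $u$ maximises $\ip{\xi(\cdot)}\eta$. Now $\ip{\xi+Z}{\xi+Z}=\ip ZZ\ge0$, so \eqref{maximality} gives $\xi+Z\in\Lambda$ whenever $|e|\le1/R$.

Consequently the $p$-dimensional space $V$ spanned by $\xi$ and the image of $D\xi(u)$ is totally null. By \eqref{maximality} again, the vectors of $\Lambda$ in $V$, together with $0$, form the closed convex cone
\[
 \Phi=\{w\in V:\ell_\eta(w)\ge0\text{ for all }\eta\in\Lambda\},\qquad\ell_\eta=-\ip\cdot\eta|_V .
\]
It has interior in $V$, and by admissibility it contains no line. Let $K$ be a compact affine section of $\Phi$, regarded as a convex body in $\R^k$. Its interior parametrises an open part of $\Lambda$.

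In this parametrisation, the map $H$ of the fibre over an interior point $w$ is replaced by an invertible affine image of it, namely $\eta\mapsto d\ell_\eta/\ell_\eta(w)$. If $\ell_\eta(w)=0$ then $\ell_\eta=0$. By the bipolar theorem the $\ell_\eta$ generate a dense convex subcone of the dual cone of $\Phi$. The closed convex hull of the range is therefore
\[
 K_w=\{b\in\R^k:1+b\cdot(w'-w)\ge0\text{ for all }w'\in K\}.
\]
This set contains the ball of radius $1/\diam K$ about $0$ and a vector of length $1/\dist(w,\partial K)$. By Lemma~\ref{graphs}(b),
\[
 \Li(K\times\Lambda)\ge\int_K\operatorname{vol}(K_w)\,dw\ge c_K\int_K\frac{dw}{\dist(w,\partial K)}=\infty .
\]
Since $\theta=\infty$ on $K\times\Lambda$, the energy is infinite. This proves the first assertion.

If distinct $\xi,\zeta\in\Lambda$ are orthogonal, \eqref{maximality} shows that the lightlike segment between them lies in $\Lambda$. At each point of the closed segment, either $f$ is not differentiable or $\|Df\|=1$. Both remaining assertions follow.
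\end{proof}

\section{The boundary seen from an interior point}\label{interior}
The estimates of this section hold on every complete maximal submanifold, without any finiteness assumption.

For $z\in\Co$ and $y\in M$ put $\phi_z(y)=-\ip zy$. This is nonnegative by (M1). If $z\in\Lambda$, then at a zero of $\phi_z$ the gradient would vanish, and the null vector $z$ would lie in the negative definite normal space. Hence $\phi_z>0$ for all $z\in\Co$. Decompose
\[
 \hat z=\frac z{\phi_z(y)}=y+T_z+N_z,\qquad T_z\in T_yM,\quad N_z\in N_yM .
\]
Then $\nabla\log\phi_z=-T_z$, and $|T_\xi|^2=1+|N_\xi|^2$ for $\xi\in\Lambda$. Define
\[
 \epsilon(y)=\max_{\xi\in\Lambda}|N_\xi|,\qquad\rho_y(z,z')=-\ip{\hat z}{\hat z'}=1-T_z\cdot T_{z'}+N_z\cdot N_{z'} .
\]
By (M2) and (M3), $\epsilon\le C$. Convexity gives
\begin{equation}\label{hull}
 |N_z|\le\epsilon(y),\qquad|T_z|^2\le1+\epsilon(y)^2\qquad(z\in\Co).
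\end{equation}
In particular $0\le\rho_y\le C$, and $\phi_z(y)$ and $\rho_y(z,z')$ change by bounded factors when $y$ moves a unit distance. We also recall the known inequality
\begin{equation}\label{distance}
 d(x,y)\le\arcosh\phi_x(y)\qquad(x,y\in M).
\end{equation}
Indeed $|\nabla\phi_x|^2\ge\phi_x^2-1$, so $\arcosh\phi_x$ has gradient of length at least one away from its only zero $x$, and one follows the gradient downwards.

The \emph{splitting at $y$} is $E=T_yM\oplus(\R y\oplus N_yM)$. In it a point $\xi\in\Lambda$ has coordinates $u_y(\xi)=T_\xi/|T_\xi|$ and $f_y(u_y(\xi))=(y+N_\xi)/|T_\xi|$. For $u=u_y(\xi)$ and $v=u_y(\eta)$,
\begin{equation}\label{visual}
 \begin{gathered}
 |f_y(u)-y|\le\epsilon(y),\qquad\kappa\le\rho_y(\xi,\eta)\le C\kappa,\\
 |f_y(u)-f_y(v)|\le|N_\xi-N_\eta|,\qquad|u-v|\le|T_\xi-T_\eta|\le C|u-v| .
 \end{gathered}
\end{equation}
Here we used that radial projection is $1$-Lipschitz outside the unit ball, and that $1/|T_\xi|$ is a component of the $1$-Lipschitz map $f_y$. Let $\omega_y$ be the measure on $\Lambda$ that corresponds under $u_y$ to spherical measure. From \eqref{measures},
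\begin{equation}\label{density-bound}
 \Li\le C_r\,\omega_y\otimes\omega_y\quad\text{on the set }\{\rho_y\ge r\}.
\end{equation}

\subsection{An envelope for the curvature}
Fix $\alpha=\frac12(1+k/s)$, so that $k/s<\alpha<1$, and set
\[
 \sigma(x)=\max_{y\in M}e^{-\alpha d(x,y)}|\II|(y).
\]
Then $|\II|\le\sigma\le C$ and $\sigma(y)\le e^{\alpha d(x,y)}\sigma(x)$. The \emph{flow line from $y$ to $\xi\in\Lambda$} is the unit speed curve $\gamma:[0,\infty)\to M$ with $\gamma(0)=y$ and $\gamma'=u_\gamma(\xi)$. Along it
\begin{equation}\label{decay}
 (\log\phi_\xi)'=-|T_\xi|\le-1 .
\end{equation}

\begin{lemma}[Thickness of the convex hull]\label{envelope}
We have $\epsilon\le\sigma/(1-\alpha)$ and $\int_M\sigma^s\le C\A_s(M)$.
\end{lemma}
\begin{proof}
Follow the flow line from $y$ to $\xi$, with $\phi=\phi_\xi$ normalised by $\phi(y)=1$. The normal part of the constant vector $\xi$ is $\phi N_\xi$. It tends to zero, and its covariant derivative is $-\II(\gamma',\phi T_\xi)$, which has length at most $-|\II|\,\phi'$. By \eqref{decay}, $|\II|(\gamma(\tau))\le e^{\alpha\tau}\sigma(y)\le\phi^{-\alpha}\sigma(y)$. Hence at $y$
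\[
 |N_\xi|\le\sigma(y)\int_0^1\phi^{-\alpha}\,d\phi .
\]

For the second assertion, Simons' identity and the bound on $\II$ give $\Delta|\II|^2\ge-C|\II|^2$. The local maximum principle \cite[Theorem~9.20]{GT} gives $|\II|(y)^s\le C\int_{B(y,1)}|\II|^s$. Therefore $\sigma(x)^s\le C\int_Me^{-\alpha sd(x,y)}|\II|(y)^s\,dy$. Integrate in $x$ and use \eqref{growth}.
\end{proof}

\subsection{Secants along a flow line}
For the flow line from $y$ to $\xi$ put
\[
 S(\tau)=\int_0^\tau\sigma\circ\gamma,\qquad I(y,\xi)=\min\{1,S(\infty)\}.
\]
Since $\sigma(\gamma(\tau))\ge e^{-\alpha\tau}\sigma(y)$, we have $\sigma(y)\le CI(y,\xi)$.

\begin{lemma}[Slope and expansion]\label{secants}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\Lambda$ is differentiable at $\xi$, then $\|Df_y(u_y(\xi))\|\le CI(y,\xi)$.
\item If $S(\tau)\le1$ and $d(y',\gamma(\tau))\le1$, then
$\displaystyle\limsup_{\eta\to\xi}\frac{|u_y(\eta)-u_y(\xi)|}{|u_{y'}(\eta)-u_{y'}(\xi)|}\le Ce^{-\tau}$.
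\end{enumerate}
\end{lemma}
\begin{proof}
Fix $\eta\ne\xi$. At a variable point of $M$ put $Z=\hat\eta-\hat\xi$, $\ell=|T_\eta-T_\xi|$ and $n=|N_\eta-N_\xi|$. Then $\ell>0$ and $n\le2\epsilon$. Also $n\le\ell$, because $\ip ZZ=2\rho(\xi,\eta)\ge0$. Along a path with unit velocity $v$ we have $\hat\xi'=(v\cdot T_\xi)\hat\xi$, and so
\begin{equation}\label{secant-ode}
 Z'=(v\cdot T_\xi)Z+\ip vZ\,\hat\eta .
\end{equation}
The tangential and normal parts of $Z'$ differ from the covariant derivatives of the corresponding parts of $Z$ by at most $|\II|\,\ell$. In particular $|\ell'|\le C\ell$.

Now take $v=T_\xi/|T_\xi|$. The identity $|T_\eta|^2-|T_\xi|^2=|N_\eta|^2-|N_\xi|^2$ gives $|\ip vZ|\le\frac12\ell^2+\epsilon n$. With Lemma~\ref{envelope}, \eqref{secant-ode} yields, almost everywhere along the flow line,
\[
 \ell'=|T_\xi|\,\ell+O(\ell^2+\sigma\ell),\qquad n'=|T_\xi|\,n+O(\sigma\ell).
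\]
The leading terms cancel in the quotient. Thus
\begin{equation}\label{secant-bounds}
 |(n/\ell)'|\le C(\sigma+n)\le C\sigma,\qquad(\log\ell)'\ge1-C(\ell+\sigma).
\end{equation}

For (a) we may assume $S(\infty)<1$. Then $\sigma\to0$ along the line, and so $n\to0$. The second inequality in \eqref{secant-bounds} prevents $\ell$ from tending to zero, so $\liminf n/\ell=0$. The first now gives $n/\ell\le CS(\infty)$ at $y$. Use \eqref{visual} and let $\eta\to\xi$.

For (b), $\ell\to0$ uniformly on $[0,\tau]$ as $\eta\to\xi$. The second inequality shows that $\ell$ is multiplied on this interval by at least $e^{\tau-C-o(1)}$. The passage from $\gamma(\tau)$ to $y'$ costs a bounded factor, and \eqref{visual} completes the proof.
\end{proof}

\subsection{Centres of triples}
For $z\in M\cup\Lambda$, $y\in M$ and $r>0$ let
\[
 G_y^z(r)=\bigl\{(\xi,\eta)\in\Lambda\times\Lambda:\ \rho_y(\xi,\eta),\ \rho_y(\xi,z),\ \rho_y(\eta,z)\ge r\bigr\}.
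\]
If $(\xi,\eta)\in G_y^z(r)$ we regard $y$ as a centre of the triple $(\xi,\eta,z)$. We need centres to exist, and we need the centres at which $\sigma$ is small to lie close together.

\begin{lemma}[Sublevel sets]\label{sublevel}
For each $A\ge1$ there are $\delta,R>0$, depending only on $A,p,q,s$, with the following property. If $P\in\Co$ and $\ip PP\le-1$, then $\{y:\phi_P(y)\le A,\ \sigma(y)\le\delta\}$ has diameter at most $R$.
\end{lemma}
\begin{proof}
Let $y,y'$ lie in the set. At $y$ we have $\phi_P^2\,(1+|N_P|^2-|T_P|^2)\ge1$. Hence $\phi_P(y)\ge c$ and $|T_P|^2\le1+\epsilon^2-A^{-2}$. For small $\delta$, \eqref{hull} gives
\[
 \rho_y(P,y')\ge1-|T_P|\sqrt{1+\epsilon^2}-\epsilon^2\ge c_A>0 .
\]
Therefore $A\ge\phi_P(y')=\phi_P(y)\,\phi_{y'}(y)\,\rho_y(P,y')\ge c\,c_A\,\phi_{y'}(y)$. Apply \eqref{distance}.
\end{proof}

\begin{lemma}[Covering and bounded overlap]\label{centres}
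Let $z\in M\cup\Lambda$, and let $\xi,\eta\in\Lambda$ be such that $\xi,\eta,z$ are pairwise nonorthogonal.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For a constant $r_0=r_0(p,q)>0$, the set $\{y:(\xi,\eta)\in G_y^z(r_0)\}$ contains a unit ball.
\item For each $r>0$ there are $\delta_r,C_r>0$, depending only on $r,p,q,s$, such that the set $\{y:(\xi,\eta)\in G_y^z(r),\ \sigma(y)\le\delta_r\}$ has volume at most $C_r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Rescale the three vectors so that their pairwise products are $-1$, and let $P$ be their sum. If $z\in\Lambda$ then $-\ip PP=6$. If $z\in M$ then $-\ip PP=6+\rho_z(\xi,\eta)$. In both cases $6\le-\ip PP\le C$.

(a) Fix $x\in M$ and let $y$ minimise $\phi_P+d(x,\cdot)$. There $|\nabla\phi_P|\le1$, and
\[
 \phi_P^2=-\ip PP+|\nabla\phi_P|^2-\phi_P^2|N_P|^2\le C .
\]
So the three functions $\phi_\xi,\phi_\eta,\phi_z$ are bounded above on $B(y,1)$. The three values of $\rho$ are the reciprocals of their pairwise products.

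(b) At a point of the set these pairwise products lie in $[c,1/r]$. Hence each of the three functions is at most $C/r$, and Lemma~\ref{sublevel} applies to $P$.
\end{proof}

\section{The curvature controls the energy}\label{upper}
This section proves the first inequality of Theorem~\ref{thmB}. We fix $o\in M$ and abbreviate $G_y=G_y^o(r_0)$.

\begin{proposition}[The upper bound]\label{upper-bound}
$\E_s(\Lambda)\le C\A_s(M)$.
\end{proposition}
\begin{proof}
\emph{Step 1: the angle seen from a centre.} Let $(\xi,\eta)\in G_y$ be points of differentiability, with coordinates $u,v$ in the splitting at $y$. In the adapted chart at $\xi$ we have $\kappa\ge c$ at $\eta$, so $\eta$ has bounded coordinates. Near $\eta$ the point $v$ is therefore a $C$-Lipschitz function of $t$. The second component in \eqref{adapted} has numerator of length at most $2\epsilon(y)$. Differentiating it gives $\|DF\|\le C(\|Df_y(v)\|+\epsilon(y))$. By \eqref{angle-upper} and Lemmas~\ref{envelope} and \ref{secants}(a),
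\[
 \tanh\theta(\xi,\eta)\le C\bigl(I(y,\xi)+I(y,\eta)\bigr).
\]
Give $M\times\Lambda$ the measure $d\lambda=d\omega_y\,dy$. For a constant $\delta>0$ to be chosen, let
\[
 X=\{(y,\xi):\sigma(y)\le\delta,\ \rho_y(\xi,o)\ge r_0\}.
\]
Lemma~\ref{centres}(a) and \eqref{density-bound} give
\begin{equation}\label{upper-reduction}
 \E_s(\Lambda)\le C\int_M\E_s(\Lambda;G_y)\,dy\le C\delta^{-s}\int_M\sigma^s+C\int_XI^s\,d\lambda .
\end{equation}

\emph{Step 2: few flow lines pass a given point.} Let $X_\tau\subset X$ be defined by $S(\tau)\le1$, and let $X_\tau(y')\subset X_\tau$ be defined by $d(\gamma(\tau),y')\le1$. We claim that
\begin{equation}\label{few-lines}
 \lambda(X_\tau(y'))\le Ce^{-k\tau}.
\end{equation}
Let $(y,\xi)\in X_\tau(y')$. Along the flow line, \eqref{hull} gives $(\log\phi_y)'\le1+C\sigma$, so $\phi_{y'}(y)=\phi_y(y')\le Ce^\tau$. By \eqref{decay},
\[
 r_0\,\phi_\xi(y)\phi_o(y)\le|\ip\xi o|\le C\phi_\xi(y')\phi_o(y')\le Ce^{-\tau}\phi_\xi(y)\phi_o(y').
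\]
Consider the vector
\[
 P=e^{-\tau}y'+\frac{e^\tau}{\phi_o(y')}\,o\in\Co ,
\]
which does not depend on $(y,\xi)$. It satisfies $\ip PP\le-2$, and the two preceding estimates give $\phi_P(y)\le A$, with $A$ independent of $\delta$. Choose $\delta$ from Lemma~\ref{sublevel}. Then the possible points $y$ lie in a set of bounded volume.

For each such $y$, apply Lemma~\ref{secants}(b) and the area formula to the Lipschitz map $u_y\circ u_{y'}^{-1}$. The possible points $\xi$ form a set of $\omega_y$-measure at most $Ce^{-k\tau}$. This proves \eqref{few-lines}.

\emph{Step 3: integration.} Since $\sigma(\gamma(\tau))^s\le C\int_{B(\gamma(\tau),1)}\sigma^s$, Fubini's theorem and \eqref{few-lines} give
\[
 \int_{X_\tau}\sigma(\gamma(\tau))^s\,d\lambda\le Ce^{-k\tau}\int_M\sigma^s .
\]
On $X$ we have $I=\int_0^\infty\sigma(\gamma(\tau))\mathbf 1_{X_\tau}\,d\tau$. Minkowski's inequality now gives
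\[
 \|I\|_{L^s(X)}\le C\|\sigma\|_{L^s(M)}\int_0^\infty e^{-k\tau/s}\,d\tau .
\]
Insert this in \eqref{upper-reduction} and use Lemma~\ref{envelope}.
\end{proof}

\section{The energy controls the curvature}\label{lower}
This section completes the proof of Theorem~\ref{thmB}. Rescaling shows that finite energy makes $\II$ tend to zero at infinity. A second rescaling, in which the normal directions are also magnified, turns this into an integral estimate.

\subsection{Rescaling}
\begin{lemma}[Limits of vanishing energy are round]\label{rescaling}
Let $(M_j,x_j)$ be pointed complete maximal submanifolds with boundaries $\Lambda_j$. If $\E_s(\Lambda_j;\{\rho_{x_j}\ge r\})\to0$ for every $r>0$, then $|\II|(x_j)\to0$.
\end{lemma}
\begin{proof}
It suffices to prove this along a further subsequence of any given subsequence. By (M2) and (M3) we may assume that the points $x_j$ and their tangent spaces are fixed, that $M_j\to M$, and that $\Lambda_j$ converges to the boundary $\Lambda$ of $M$. Use the common splitting at $x_j$.

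Choose $r_j\to0$ so slowly that the energy of $\{\rho_{x_j}\ge r_j\}$ tends to zero. Then choose points of differentiability $u_j$ such that the integral of $\tanh^s\theta_j\,J_j\,dt$ over the fibre of this set above $u_j$ tends to zero. We may assume $u_j\to u$ and $a_j=Df_j(u_j)\to a$. By Lemma~\ref{graphs}(c) the graph functions $F_j$ at these points converge to a graph function $F$ of $\Lambda$.

By \eqref{adapted} and \eqref{visual}, any fixed ball $D\subset\R^k$ lies in the chosen fibre for large $j$. By Lemma~\ref{graphs}(b), all sufficiently large balls about $0$ satisfy the hypothesis of Lemma~\ref{one-fibre}. Hence $\|a\|<1$ and $F(t)=F(0)+at$. The closure of this plane is a round sphere contained in $\Lambda$, and so equal to $\Lambda$. Thus $M$ is totally geodesic.
\end{proof}

\begin{proposition}[Decay at infinity]\label{flatness}
If $\E_s(\Lambda)<\infty$, then $|\II|$ and $\sigma$ tend to zero at infinity in $M$. For every $\delta>0$ there is $c_\delta>0$ such that $\E_s(\Lambda)\le c_\delta$ implies $\sigma\le\delta$ everywhere.
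\end{proposition}
\begin{proof}
The second assertion is immediate from Lemma~\ref{rescaling}. For the first, let $x_j$ leave every compact set. After passing to a subsequence, $\lambda_jx_j\to\zeta\in\Lambda$ for some $\lambda_j\to0^+$. If $\xi,\eta\notin\zeta^\perp$, then $\phi_\xi(x_j)$ and $\phi_\eta(x_j)$ tend to infinity, so $\rho_{x_j}(\xi,\eta)\to0$. By Proposition~\ref{spacelike} this holds for $\Li$-almost every pair. Dominated convergence verifies the hypothesis of Lemma~\ref{rescaling}. Thus $|\II|\to0$, and the decay of $\sigma$ follows from its definition.
\end{proof}

\subsection{The estimate at a peak}
Call $x$ a \emph{peak} if $\sigma(x)=|\II|(x)$. Around a peak the curvature grows at most like $e^{\alpha d}$. Since $\alpha<1$, this makes the magnified boundary converge uniformly.

\begin{proposition}[A peak carries energy]\label{peak}
There are $r_1,\delta_1,C>0$, depending only on $p,q,s$, such that for every $o\in M$ and every peak $x$ with $\sigma(x)\le\delta_1$,
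\[
 \sigma(x)^s\le C\,\E_s\bigl(\Lambda;G_x^o(r_1)\bigr).
\]
\end{proposition}
\begin{proof}
Otherwise there are submanifolds $M_j$, points $o_j\in M_j$ and peaks $x_j$ with
\begin{equation}\label{peak-contra}
 0<\sigma_j=|\II|(x_j)\to0,\qquad\E_s\bigl(\Lambda_j;G_{x_j}^{o_j}(1/j)\bigr)\le\sigma_j^s/j .
\end{equation}
Normalise so that $x_j=x$, with fixed tangent space $U$ and normal space $N$. Let $\pi:E\to N$ be the orthogonal projection. By Lemma~\ref{envelope} and \eqref{visual}, the maps $f_j$ in the splitting at $x$ converge to the constant $x$. By (M2), $M_j$ converges to the hyperbolic space $\Hy^p\subset\R x\oplus U$. We pass to subsequences without comment.

\emph{Step 1: the interior limit.} On $M_j$ put $w_j=\pi/\sigma_j$. Then $\Delta w_j=pw_j$, and \eqref{hull} at $x$ gives $|w_j|\le C\phi_x$. By interior estimates $w_j$ converges smoothly on compact sets to a map $w:\Hy^p\to N$. Since $\nabla^2w_j(x)=\II(x)/\sigma_j$,
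\begin{equation}\label{jet}
 w(x)=0,\qquad dw(x)=0,\qquad|\nabla^2w(x)|=1 .
\end{equation}

\emph{Step 2: the boundary limit.} Let $z_j(u)$ be the vector of $\Lambda_j$ over $u\in\Sp^k$, scaled so that $\ip{z_j(u)}x=-1$. Put $g_j(u)=\pi z_j(u)/\sigma_j$. We show that $g_j$ converges uniformly.

Use polar coordinates $(R,u)$ about $x$ in $\Hy^p$. Fix $R>0$ and a sequence $u_j\to u$, and choose $y_j\in M_j$ tending to $y=x\cosh R+u\sinh R$. Decompose at $y_j$:
\[
 z_j(u_j)=\phi_j\,(y_j+T_j+N_j).
\]
The left side tends to $x+u=e^{-R}(y+\partial_R)$, so $\phi_j\to e^{-R}$ and $T_j\to\partial_R$. Moreover $|N_j|\le C\sigma(y_j)\le Ce^{\alpha R}\sigma_j$ for large $j$, and the normal spaces at $y_j$ tend to $N$. Applying $\pi/\sigma_j$ gives, for large $j$,
\[
 \bigl|g_j(u_j)-\phi_j\bigl(w_j(y_j)+dw_j(T_j)\bigr)\bigr|\le Ce^{-(1-\alpha)R}.
\]
The sequence $u_j$ was arbitrary, and so
\[
 \limsup_j\ \sup_{u\in\Sp^k}\bigl|g_j(u)-e^{-R}(w+\partial_Rw)(R,u)\bigr|\le Ce^{-(1-\alpha)R}.
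\]
Letting $R\to\infty$ shows that $(g_j)$ is uniformly Cauchy. Call its continuous limit $g$.

\emph{Step 3: $g$ is affine.} By \eqref{hull}, the vectors $o_j/\phi_{o_j}(x)$ tend to $x+\lambda e$, with $e\in\Sp^k$ and $0\le\lambda\le1$. Let $K\subset\Sp^k\setminus\{e\}$ be a closed cap centred at $-e$, and let $B$ be a closed cap disjoint from $K\cup\{e\}$. For $(u,v)\in B\times K$ the three values of $\rho_x$ converge uniformly to $1-u\cdot v$, $1-\lambda u\cdot e$ and $1-\lambda v\cdot e$. These are positive, so $B\times K\subset G_x^{o_j}(1/j)$ for large $j$.

By \eqref{peak-contra} there are points of differentiability $u_j\in B$ for which the integral of $\tanh^s\theta_j\,J_j\,dt$ over $K$ is $o(\sigma_j^s)$. Assume that $u_j\to u$ and that $Df_j(u_j)$ converges. The graph functions $F_j$ at these points tend to $0$. Their variable $t$ tends to the stereographic coordinate
\[
 t(v)=\frac{v-(u\cdot v)u}{1-u\cdot v}.
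\]
Let $D$ be a closed ball in the interior of the ball $t(K)$. For large $j$ it corresponds to a subset of $K$. By Lemma~\ref{one-fibre}, $F_j/\sigma_j$ is within $o(1)$ of an affine map, uniformly on $D$.

On the other hand $f_j=x+\sigma_jg_j+O(\sigma_j^2)$. Formula \eqref{adapted} shows that, uniformly on $D$,
\[
 \frac{F_j(t)}{\sigma_j}\longrightarrow\frac{g(v)-g(u)}{1-u\cdot v},\qquad t=t(v).
\]
The limit must be affine in $t$. Multiplying by $1-u\cdot v$ shows that $g$ is affine in $v$ there. Now let $D$ exhaust $t(K)$, and then let $K$ exhaust $\Sp^k\setminus\{e\}$. By continuity, $g(v)=L(x+v)$ on all of $\Sp^k$, for a linear map $L:E\to N$ vanishing on $N$.

\emph{Step 4: the contradiction.} The linear map $\pi/\sigma_j-L$ tends to zero uniformly on the vectors $z_j(u)$. For $y\in M_j$ the vector $y/\phi_x(y)$ is a convex combination of these. Hence $w=L|_{\Hy^p}$. The first two conditions in \eqref{jet} force $L=0$, contrary to the third.
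\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}
\begin{proof}[Proof of Theorem~\ref{thmB}]
In view of Proposition~\ref{upper-bound}, assume $\E_s(\Lambda)<\infty$. Fix $o\in M$. Choose a constant $r>0$ such that $G_y^o(r_1)\subset G_{y'}^o(r)$ whenever $d(y,y')\le1$. With $\delta_r$ from Lemma~\ref{centres}(b), put
\[
 \delta=\min\{\delta_1,e^{-1}\delta_r\},\qquad h(y)=\E_s\bigl(\Lambda;G_y^o(r)\bigr)\,\mathbf 1_{\{\sigma(y)\le\delta_r\}} .
\]
That lemma and Fubini's theorem give $\int_Mh\le C\E_s(\Lambda)$. The set $Y=\{\sigma>\delta\}$ is bounded by Proposition~\ref{flatness}.

Given $x$, choose $y$ with $\sigma(x)=e^{-\alpha d(x,y)}|\II|(y)$. Then $\sigma(y)\le e^{\alpha d(x,y)}\sigma(x)=|\II|(y)$, so $y$ is a peak. If $y\notin Y$, Proposition~\ref{peak} gives $\sigma(y)^s\le Ch(y')$ for every $y'\in B(y,1)$. In either case
\[
 \sigma(x)^s\le C\int_Me^{-\alpha sd(x,y')}h(y')\,dy'+Ce^{-\alpha sd(x,Y)},
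\]
where the last term is absent if $Y$ is empty. Since $\alpha s>k$, \eqref{growth} shows that $\A_s(M)\le\int\sigma^s<\infty$. If $\E_s(\Lambda)\le c_\delta$, then $Y$ is empty and $\A_s(M)\le C\E_s(\Lambda)$.
\end{proof}

\section{The Sobolev classes}\label{sobolev}
This section proves Theorems~\ref{thmA} and \ref{thmC}. Fix a chart at $\zeta\in\Lambda$ with graph function $F$, and write $m(t)=(t,F(t))$. For a chord $\chi=m(t')-m(t)$ with $Q=\ip\chi\chi>0$, let $R_\chi$ be the reflection in $\chi^\perp$. Differentiation gives
\[
 \partial_{t_i}\partial_{t'_j}\log Q=-\frac2Q\,\ip{\partial_im(t)}{R_\chi\partial_jm(t')} .
\]
Let $v_F=\det(I-DF^{\mathsf T}DF)^{1/2}$. By \eqref{measures} and \eqref{chart}, at pairs with spacelike tangent planes,
\begin{equation}\label{reflection}
 d\V=\Bigl(\frac2Q\Bigr)^kv_F(t)v_F(t')\,dt\,dt',\qquad
 \cosh\theta=\frac{|\det\ip{\partial_im(t)}{R_\chi\partial_jm(t')}|}{v_F(t)v_F(t')} .
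\end{equation}

\subsection{Midpoints and summation over scales}
\begin{lemma}[Midpoints seen from a centre]\label{midpoints}
There is $\delta_2>0$ with the following property. Let $\sigma(y)\le\delta_2$, and let $t,t'$ represent a pair in $G_y^\zeta(r_0)$. In the chart at $\zeta$ adapted to the splitting at $y$, let $(X,Y)$, $(X',Y')$, $(\bar X,\bar Y)$ be the points with parameters $t,t',\bar t$. Then
\[
 |X-X'|\ge c,\qquad|Y|+|Y'|+|\bar Y|+|X+X'-2\bar X|\le C\sigma(y).
\]
If $k=1$, then also $\nu(G_y^\zeta(r_0))\le C$.
\end{lemma}
\begin{proof}
Let $F_y$ be the graph function in the adapted chart. By \eqref{adapted} and \eqref{visual}, the first two points have bounded coordinates, and $|F_y|\le C_R\,\sigma(y)$ on the ball of radius $R$. By \eqref{chart} and $\rho_y\ge r_0$, we have $|X-X'|\ge c$.

The two charts differ by an affine similarity, and the level sets of $t$ are negative definite $q$-planes. Such planes have the form $X-bY=\text{constant}$ with $\|b\|<1$. After an affine change of the variable $t$, depending on $y$, we may therefore assume that $t=X-bY$. This change preserves midpoints, and it preserves $\nu$ if $k=1$.

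Now $t=X+O(\sigma(y))$ and $t'=X'+O(\sigma(y))$. For small $\delta_2$ the points $t,t'$ are bounded and a definite distance apart, which gives the bound on $\nu$. Finally $\bar X$ is the fixed point of the contraction $Z\mapsto\bar t+bF_y(Z)$. For small $\delta_2$ this preserves the closed unit ball about $\bar t$. Hence $\bar X$ is bounded, $\bar Y=O(\sigma(y))$ and $\bar X=\bar t+O(\sigma(y))$.
\end{proof}

For a function $\psi\ge0$ of pairs put $\psi_\lambda(t,t')=\psi(t,t+\lambda(t'-t))$, and define
\[
 \Sigma\psi(t,t')=\sum_{j\ge0}\bigl(\psi_{2^{-j}}(t,t')+\psi_{2^{-j}}(t',t)\bigr).
\]
A change of variables and Minkowski's inequality give, for $r\ge1$,
\begin{equation}\label{scales}
 \|\psi_\lambda\|_{L^r(\nu)}=\lambda^{k/r}\|\psi\|_{L^r(\nu)},\qquad\|\Sigma\psi\|_{L^r(\nu)}\le Cr\|\psi\|_{L^r(\nu)} .
\end{equation}
Martin--Yao \cite[Section~6]{MY} sum midpoint defects over dyadic scales in this way for real homeomorphisms.

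Our slopes may approach the light cone, and then $\Li$ can exceed $\nu$ by an exponential factor. The next lemma absorbs that factor. It is a metric-valued form of the familiar exponential integrability of critical Sobolev functions.

\begin{lemma}[Exponential integrability]\label{exponential}
Let $k=1$, let $|F'|<1$ almost everywhere, and suppose that $\Omega(t,t')=d_{\mathbb B}(F'(t),F'(t'))$ lies in $L^s(\nu)$. Put $\Omega^*(t,t')=d_{\mathbb B}(F'(t),\mu(t,t'))$. Then for every $A\ge1$
\begin{equation}\label{chord-mean}
 e^{A\Omega^*}\le\int_0^1e^{3A\Omega_\lambda}\,d\lambda ,
\end{equation}
and both $e^{A\Omega}-1$ and $e^{A\Omega^*}-1$ lie in $L^s(\nu)$.
\end{lemma}
\begin{proof}
Identify a pair with the interval $I$ that it bounds, and let $\psi(I)$ be the mean of $\Omega$ over $I\times I$. Jensen's inequality and Fubini's theorem give $\psi\in L^s(\nu)$. If $I\subset I'\subset3I$ then $\psi(I)\le9\psi(I')$, and these $I'$ form a set of fixed positive $\nu$-measure. Hence $\psi$ is bounded, and it tends uniformly to zero as $|I|\to0$ or $|I|\to\infty$.

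The mean of $\Omega$ over the product of $I$ with one of its halves is at most $2\psi(I)$. Halving repeatedly towards $t$ and towards $t'$, the triangle inequality gives $\Omega\le C\Sigma\psi$ at pairs of Lebesgue points.

Given $\delta>0$, write $\psi=\psi'+\psi''$, where $0\le\psi''\le\delta$ and $\psi'$ is the restriction of $\psi$ to a compact range of lengths. The number of nonzero terms in $\Sigma\psi'$ is bounded, so $\Sigma\psi'\in L^\infty\cap L^s(\nu)$. By \eqref{scales},
\[
 \int(\Sigma\psi'')^{s+l}\,d\nu\le\bigl(C(s+l)\bigr)^{s+l}\delta^l\int\psi^s\,d\nu\qquad(l\ge0).
\]
Use $(e^x-1)^s\le x^se^{sx}$ and expand the exponential. For small $\delta$, depending on $A$, the series converges, and $e^{CA\Sigma\psi''}-1\in L^s(\nu)$. Since $\Sigma\psi'\in L^\infty\cap L^s(\nu)$, it follows that $e^{A\Omega}-1\in L^s(\nu)$.

To prove \eqref{chord-mean}, write $m'=v_F\mathbf t$ with $\mathbf t$ a unit spacelike vector, and let brackets denote the mean over $x$ between $t$ and $t'$. The vector $(1,\mu)=[v_F\mathbf t]$ has Lorentzian length at least $[v_F]$, by the reverse triangle inequality. Its component along $\mathbf t(t)$, added to the length of its orthogonal component, is at most $[v_Fe^{\Omega(t,x)}]$. That sum equals $e^{\Omega^*}$ times the Lorentzian length. Since $v_F=\sech d_{\mathbb B}(0,F')$, we have $|\log(v_F(x)/v_F(t))|\le\Omega(t,x)$. Therefore
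\[
 e^{\Omega^*}\le\frac{[v_Fe^\Omega]}{[v_F]}\le\frac{[e^{2\Omega}]}{[e^{-\Omega}]}\le[e^{3\Omega}] .
\]
Jensen's inequality gives \eqref{chord-mean}. The last assertion follows from \eqref{chord-mean}, \eqref{scales} and Minkowski's inequality.
\end{proof}

\subsection{Proofs of Theorems~\ref{thmA} and \ref{thmC}}
\begin{proof}[Proof of Theorem~\ref{thmA}]
Write $\beta(t,t')=d_{\mathbb B}(\mu(t,t'),\mu(t,\bar t\,))$.

(i)$\Rightarrow$(iii). The energy is finite by Theorem~\ref{thmB}. By Proposition~\ref{spacelike} all chords are spacelike, so $\beta$ is continuous off the diagonal. Lemma~\ref{centres}(a) gives
\begin{equation}\label{beta-cover}
 \int\beta^s\,d\nu\le C\int_M\int_{G_y^\zeta(r_0)}\beta^s\,d\nu\,dy .
\end{equation}
Suppose $\sigma(y)\le\delta_2$, after decreasing $\delta_2$ if necessary. In the chart of Lemma~\ref{midpoints} both chords have slope $O(\sigma(y))$. The hyperbolic distance between slopes does not depend on the chart, so the inner integral is at most $C\sigma(y)^s$.

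The remaining points $y$ form a bounded set by Proposition~\ref{flatness}. The corresponding sets $G_y^\zeta(r_0)$ lie in one compact subset of $\{t\ne t'\}$, where $\beta$ is bounded. Lemma~\ref{envelope} now shows that \eqref{beta-cover} is finite.

(iii)$\Rightarrow$(ii). By \eqref{scales}, $\Sigma\beta\in L^s(\nu)$. For almost every pair the slopes $\mu(t,t+2^{-j}(t'-t))$ therefore form a Cauchy sequence for $d_{\mathbb B}$. They converge to $F'(t)$, so $|F'(t)|<1$. The triangle inequality gives $\Omega\le\Sigma\beta$.

(ii)$\Rightarrow$(i). Let $F$ be any $1$-Lipschitz map satisfying (ii). We first identify the closure of its graph. By Lemma~\ref{exponential} there is a point $t$ with
\[
 \int_\R\bigl(e^{12\Omega(t,x)}-1\bigr)^s\frac{dx}{(x-t)^2}<\infty .
\]
The integral of $e^{12\Omega(t,x)}$ between $t$ and $t'$ is then $O(|t'|^2)$ as $|t'|\to\infty$. By \eqref{chord-mean}, $e^{4\Omega^*(t,t')}=O(|t'|)$. Since
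\begin{equation}\label{chord-length}
 Q=(t-t')^2\sech^2d_{\mathbb B}(0,\mu),
\end{equation}
$Q$ grows at least like $|t'|^{3/2}$. By \eqref{chart}, both ends of the graph converge to the ray $\zeta$. Adding $\zeta$ produces a Jordan curve whose distinct rays have negative products. Such a curve projects injectively, hence bijectively, to $\Sp^1$, so it is an admissible sphere. With (M2) this proves the last sentence of the theorem. If $F$ came from a given $\Lambda$, the curve is all of $\Lambda$.

On unit spacelike vectors $-R_\chi$ is the point reflection of hyperbolic space about $\mu(t,t')$. Put $D=\Omega^*(t,t')+\Omega^*(t',t)$. Then \eqref{reflection} gives $\theta\le D$. Since $\log\cosh$ is $1$-Lipschitz, \eqref{reflection} and \eqref{chord-length} also give $d\V\le2e^D\,d\nu$. Hence
\[
 \E_s(\Lambda)\le2\int D^se^{2D}\,d\nu\le2\int(e^{3D}-1)^s\,d\nu .
\]
Now $2e^{3D}\le e^{6\Omega^*(t,t')}+e^{6\Omega^*(t',t)}$, so Lemma~\ref{exponential} makes this finite. Theorem~\ref{thmB} gives (i).
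\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Here constants may depend on $\Lip F<1$. As $Q$ is comparable to $|t-t'|^2$, the sphere $\Lambda$ is the graph together with $\zeta$. By \eqref{reflection}, the measures $\Li$ and $\nu$ are comparable.

Put $\Omega(t,t')=\|DF(t)-DF(t')\|$. The expression for $\cosh\theta$ in \eqref{reflection} is a smooth function of the two slopes and the direction of $\chi$, which range over compact sets of spacelike data. It attains its minimum $1$ when the slopes agree and $\chi$ lies in the common tangent plane. Thus $\theta$ is bounded by a multiple of the distance to that locus. For almost every pair we obtain
\begin{equation}\label{angle-sobolev}
 \theta\le C\Bigl(\Omega+\int_0^1\Omega_\lambda\,d\lambda\Bigr).
\end{equation}
If $\Omega\in L^s(\nu)$, then \eqref{scales} and Theorem~\ref{thmB} give $\A_s(M)<\infty$.

Conversely, suppose $\A_s(M)<\infty$, and now put
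\[
 \beta(t,t')=\frac{|F(t)+F(t')-2F(\bar t\,)|}{|t-t'|}\le1,\qquad Z=m(t)+m(t')-2m(\bar t\,).
\]
Then $\beta^2\le|\ip ZZ|/Q$, and the right side does not depend on the chart. Lemma~\ref{midpoints} gives $\beta\le C\sigma(y)$ on $G_y^\zeta(r_0)$ when $\sigma(y)$ is small, and the bound is trivial otherwise. By \eqref{density-bound} these sets have bounded $\nu$-measure. As in \eqref{beta-cover}, $\beta\in L^s(\nu)$.

The normalised Taylor remainder
\[
 \varrho(t,t')=\frac{|F(t')-F(t)-DF(t)(t'-t)|}{|t'-t|}
\]
is at most $\Sigma\beta$, by repeated halving, so it lies in $L^s(\nu)$. Compare the affine Taylor polynomials at $t$ and $t'$ on the ball $B$ with centre $\bar t$ and radius $|t-t'|/4$. This gives
\[
 \Omega(t,t')\le\frac C{\operatorname{vol}B}\int_B\bigl(\varrho(t,x)+\varrho(t',x)\bigr)\,dx .
\]
Jensen's inequality and Fubini's theorem now give $\Omega\in L^s(\nu)$.

Finally let $\Lambda$ be spacelike and of class $C^{1,\gamma}$. Then $\Lip f<1$, so distinct points are nonorthogonal and $\Li$ has bounded density away from the diagonal. Near the diagonal, \eqref{angle-sobolev} and the comparison of $\Li$ with $\nu$ hold in finitely many small coordinate balls. There $\theta\le C|t-t'|^\gamma$, with $C$ depending on $\Lambda$. The energy is finite because $\gamma s>k$.
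\end{proof}

\section{Connections and questions}
We end with one consequence and two matters left open.

\paragraph{The volume of the convex hull.}
If $q\ge p$, then $\Co\cap\Hy^{p,q}$ has volume at most $C\A_q(M)$. Indeed, for an interior point $z$ the function $\phi_z$ is proper on $M$. At a minimum $y$ we have $T_z=0$, so $z=(y+N_z)/(1+|N_z|^2)^{1/2}$ with $|N_z|\le\epsilon(y)$. This map from the normal bundle has bounded Jacobian. The volume is thus at most $C\int_M\epsilon^q$, and Lemma~\ref{envelope} applies with $s=q$. In particular, for $q\ge2$ every curve satisfying Theorem~\ref{thmA}(ii) with $s=2$ has a convex hull of finite volume. Lemistre \cite{Lemistre} estimates hull volumes in $\Hy^{2,2}$ by the same kind of slicing, at the opposite extreme of lightlike polygons.

\paragraph{Large energy.}
For large finite energy our proof gives $\A_s(M)<\infty$, but no bound in terms of $\E_s(\Lambda)$ alone. Such a bound would need control of the set $Y$ in the proof of Theorem~\ref{thmB}, which may contain large, nearly flat regions.

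\paragraph{Small exponents.}
The inequality $s>p-1$ enters through the choice of $\alpha$ and through Morrey's inequality. The range $s\le p-1$ is not treated here.

\end{document}
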